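# Dimension-free stability for the optimal Young inequality and its converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add a remainder term to the sharp Young convolution inequality and to its converse. The remainder is the squared Hellinger distance to the Gaussian extremizers, with a coefficient that does not depend on the dimension. For Young's inequality we determine the best coefficient up to an absolute factor, for all exponents and all dimensions. For the converse we do the same when $r$ is bounded away from $0$. As a limit we obtain a quadratic, dimension-free stability estimate for the entropy power inequality, valid for all densities of finite entropy.

## 1. Introduction

Let $1/p+1/q=1+1/r$, with either $p,q,r\in(1,\infty)$ (the *forward case*) or $p,q,r\in(0,1)$ (the *reverse case*). Define $t'$ by $1/t+1/t'=1$, and put $C_t^2=t^{1/t}/|t'|^{1/t'}$ and $A=C_pC_q/C_r$. For probability densities $f,g$ on $\mathbb R^n$ set
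$$\mathcal Y(f,g)=A^{-n}\,\|f^{1/p}*g^{1/q}\|_r .$$
The main theorem of Barthe's paper [Ba], due to Beckner [Be] and Brascamp–Lieb [BL], says that
$$\mathcal Y(f,g)\le1\ \text{ (forward case)},\qquad \mathcal Y(f,g)\ge 1\ \text{ (reverse case)}.\tag{1}$$

Write $\gamma_{a,\Sigma}$ for the Gaussian density with mean $a$ and covariance $\Sigma>0$, and $H(f,g)=\|\sqrt f-\sqrt g\|_2$ for the Hellinger distance. The distance $d_{p,q}$ to the equality cases of (1) is given by
$$d_{p,q}(f,g)^2=\inf_{a,b,\Sigma}\Big[H^2\big(f,\gamma_{a,\Sigma/(p|p'|)}\big)+H^2\big(g,\gamma_{b,\Sigma/(q|q'|)}\big)\Big].$$

### Previous results

*Forward case.* Christ proved qualitative stability [C1], and quadratic stability in $L^p\times L^q$ for $p,q\le2$ [C2]. Bennett and Christ [BC] showed that quadratic stability in $L^p$ fails for $p>2$. The best result I know is Ammari's theorem on extremizable Brascamp–Lieb data [Am, Theorem 1.1]. For Young's inequality it gives
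$$\mathcal Y(f,g)\le 1-c(n,p,q)\,d_{p,q}(f,g)^2,$$
with an unspecified constant depending on the dimension and the exponents. Ammari and Figalli [AF] treat forward data without extremizers, again with constants depending on the datum.

*Reverse case.* The equality cases are known [Ba], but I know of no stability estimate, even for $n=1$. Sharp stability is known for the limiting Prékopa–Leindler inequality [FHT].

*Entropy power inequality.* El Fartass, Gavalakis and Kontoyiannis [EGK] recently proved $L^1$ stability for general densities, in fixed dimension, with equal weights and without a rate. Quantitative results such as [CFP, EM] assume log-concavity or related conditions. In general, stability fails in relative entropy and in quadratic Wasserstein distance [CFP].

### New results

Put
$$m(p,q)=\min\Big\{\frac1{|p'|},\frac1{|q'|},\frac1r\Big\}.$$

**Theorem 1.** *There is an absolute constant $\kappa>0$, and for each $r_0\in(0,1)$ a constant $\kappa(r_0)>0$, such that the following hold for all $n\ge1$ and all probability densities $f,g$ on $\mathbb R^n$.*

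*(a) In the forward case,*
$$\mathcal Y(f,g)\le 1-\kappa\, m(p,q)\,d_{p,q}(f,g)^2 .$$

*(b) In the reverse case, if $r\ge r_0$,*
$$\mathcal Y(f,g)\ge 1+\kappa(r_0)\, m(p,q)\,d_{p,q}(f,g)^2 .$$

*(c) For any $n,p,q$, the power $2$ cannot be lowered, and the coefficient of $d_{p,q}^2$ in such an inequality cannot exceed $2m(p,q)/\min\{1,r\}$.*

Since $\|f-g\|_1\le2H(f,g)$, the deficit also controls the squared $L^1$ distance. The sharp dependence on the exponents lets us pass to the limit $p,q,r\to1$. Below, $h$ denotes differential entropy.

**Theorem 2.** *Let $X,Y$ be independent random vectors in $\mathbb R^n$ with densities $f,g$ and finite entropies, and let $0<\lambda<1$. With the absolute constant $\kappa$ of Theorem 1,*
$$h(\sqrt\lambda X+\sqrt{1-\lambda}\,Y)-\lambda h(X)-(1-\lambda)h(Y)\ \ge\ \kappa\min\{\lambda,1-\lambda\}\inf_{a,b,\Sigma}\big[H^2(f,\gamma_{a,\Sigma})+H^2(g,\gamma_{b,\Sigma})\big].$$

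As in [Ba], all functions are non-negative. The constants are effective, but I have not computed them. I make no claim about the optimal behaviour of $\kappa(r_0)$ as $r_0\to0$.

### Method

The outline is that of Bianchi–Egnell [BE]: a local spectral estimate, followed by a global step. As in [DEFFL, AF], the global step uses a flow. Hermite expansions give the spectral gap in [C2, Am], and Wiener chaos plays that role here. Formula (11) below is the stochastic form of heat-flow monotonicity [CLL, BCCT, BB]; see [Le, EM] for related stochastic arguments. Lemma 6 is in the spirit of the Hellinger process [JS].

The main new step is to stop the three heat martingales as soon as one of them has moved by a fixed amount, and to apply (1) conditionally at that time. This removes all large and small values of the densities, in both cases at once. Hypercontractivity then shows that stopping costs little, uniformly in the dimension and in the exponents.

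**Convention.** Constants, including those implied by $\lesssim$ and by the word "small", are absolute in the forward case and depend only on $r_0$ in the reverse case.

## 2. Gaussian form and reduction to a local estimate

### 2.1. Three unit vectors

Put $\theta=1/r'$, $\lambda=r'/p'$ and $\mu=r'/q'$, so that $\lambda,\mu>0$ and $\lambda+\mu=1$. Set
$$c_1=\tfrac1p=1-\lambda\theta,\qquad c_2=\tfrac1q=1-\mu\theta,\qquad c_3=\theta,\qquad \nu=c_1c_2c_3,$$
$$w_1=\sqrt{\lambda c_1},\qquad w_2=\sqrt{\mu c_2},\qquad w_3=-\sqrt{1-\theta},\qquad s_i=w_i/\sqrt{c_1c_2}.$$
Then $\sum c_i=2$ and $\sum|c_i|\lesssim1$. The number $\nu$ is positive in the forward case and negative in the reverse case.

Choose unit vectors $u_1,u_2\in\mathbb R^2$ with $u_1\cdot u_2=-\theta\sqrt{\lambda\mu/(c_1c_2)}$. This is possible because $c_1c_2-\lambda\mu\theta^2=1-\theta>0$. Then $|w_1u_1+w_2u_2|^2=1-\theta$, so the relation $\sum w_iu_i=0$ defines a unit vector $u_3$.

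Write $\rho_{ij}=u_i\cdot u_j$. One finds $\rho_{13}=\sqrt{\lambda(1-\theta)/c_1}$ and $\rho_{23}=\sqrt{\mu(1-\theta)/c_2}$. Substitution gives
$$\sum_i s_iu_i=0,\qquad c_ic_j\rho_{ij}=c_i\delta_{ij}-\nu s_is_j,\qquad 1-\rho_{ij}^2=s_l^2\ \text{ if }\{i,j,l\}=\{1,2,3\}.\tag{2}$$
The first two identities give $\sum_jc_j\rho_{ij}u_j=u_i$. Hence $\sum_jc_j\,u_j\otimes u_j$ is the identity.

Put $\alpha=\min_i|s_i|$. The numbers $1-c_i$ are $1/p',1/q',1/r$, and they sum to $1$. So (2) gives
$$|\nu|\alpha^2=\min_i|c_i(1-c_i)|\ge\tfrac12\, m(p,q).\tag{3}$$

**Lemma 3.** *If $|s_l|=\alpha$ and $i\ne l$, then $|s_i|\gtrsim1$ and $|\rho_{il}|\lesssim\alpha$.*

*Proof.* The vectors $s_iu_i$ are the sides of a triangle, and the angle opposite side $i$ has sine $|s_i|$. In the forward case (2) gives $s_is_j\rho_{ij}<0$ for $i\ne j$, so the triangle is acute. If its smallest angle is $\varphi$, the other two lie between $\max\{\pi/4,\pi/2-\varphi\}$ and $\pi/2$. Hence $|s_i|\ge1/\sqrt2$ and $|\rho_{il}|\le\sin\varphi=\alpha$.

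In the reverse case assume $\lambda\le\mu$, so that $1<c_1\le c_2<1/r$. Then
$$s_1^2=\lambda/c_2\ \le\ s_2^2=\mu/c_1\ \le\ s_3^2=1/(rc_1c_2).$$
Moreover $s_2^2\ge r/2$ and $\rho_{12}^2,\rho_{13}^2\le s_1^2/r^2$. ∎

### 2.2. The three-function inequality

Let $\gamma=\gamma_{0,I}$. A *triple* $\mathbf f=(f_1,f_2,f_3)$ consists of Borel functions $f_i\ge0$ with $\int f_i\gamma=1$, where $f_i>0$ everywhere if $c_i<0$. For $u=(u^1,u^2)\in\mathbb R^2$ and $z=(z_1,z_2)\in(\mathbb R^n)^2$, write $u\cdot z=u^1z_1+u^2z_2$. Let $G$ be standard Gaussian in $(\mathbb R^n)^2$, and define
$$J(\mathbf f)=\mathbb E\prod_if_i(u_i\cdot G)^{c_i}=\int\prod_i(f_i\gamma)(u_i\cdot z)^{c_i}\,dz,\qquad \Delta(\mathbf f)=\frac{1-J(\mathbf f)}{\nu}.$$

Let $\phi_i$ be the density of the image of $f_i\gamma$ under $x\mapsto|w_i|x$. The substitution $x=w_1u_1\cdot z$, $y=w_2u_2\cdot z$ has Jacobian $(\lambda\mu(1-\theta))^{n/2}$, and
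$$\frac{\lambda\mu(1-\theta)}{\prod_i|w_i|^{2c_i}}=\lambda^{\lambda\theta}\mu^{\mu\theta}(1-\theta)^{1-\theta}c_1^{-c_1}c_2^{-c_2}=A^2.\tag{4}$$
Therefore
$$J(\mathbf f)=A^{-n}\int(\phi_1^{1/p}*\phi_2^{1/q})\,\phi_3^{\theta}.\tag{5}$$
By Hölder's inequality, its reverse form, and (1),
$$J\le\mathcal Y(\phi_1,\phi_2)\le1\ \text{ (forward)},\qquad J\ge\mathcal Y(\phi_1,\phi_2)\ge1\ \text{ (reverse)}.\tag{6}$$
Thus $\Delta\in[0,\infty]$ in both cases.

Let $P_tf=f*\gamma_{0,tI}$ and $P_0f=f$. For $0<t<1$, the function $P_tf_i$ is finite, positive and continuous. Apply $\Delta\ge0$ to the functions $f_i(u_i\cdot z+\sqrt t\,\cdot)$, normalized to form a triple. For all $z$ and $0\le t<1$ this gives
$$\frac1\nu\Big[\prod_i\big(P_tf_i(u_i\cdot z)\big)^{c_i}-\mathbb E\prod_if_i\big(u_i\cdot(z+\sqrt t\,G)\big)^{c_i}\Big]\ge0.\tag{7}$$

Define
$$d(\mathbf f)^2=\inf\Big\{\sum_iH^2(f_i\gamma,\gamma_{a_i,\Sigma}):\ \Sigma>0,\ \sum_is_ia_i=0\Big\}.$$

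**Theorem 4.** *Every triple satisfies $\Delta(\mathbf f)\gtrsim\alpha^2d(\mathbf f)^2$.*

*Proof of Theorem 1(a),(b) from Theorem 4.* Let $k=f^{1/p}*g^{1/q}$. We may assume $\|k\|_r<\infty$. For $0<t<1$ take
$$\phi_1=f,\qquad \phi_2=g,\qquad \phi_3=(1-t)\,k^r/\|k\|_r^r+t\gamma .$$
By (5), $J\ge(1-t)^\theta\mathcal Y(f,g)$ if $\theta>0$, and $J\le(1-t)^\theta\mathcal Y(f,g)$ if $\theta<0$. Also $d(\mathbf f)\ge d_{p,q}(f,g)$, because $|\theta|w_1^2=1/(p|p'|)$ and $|\theta|w_2^2=1/(q|q'|)$. Now use $J=1-\nu\Delta$, Theorem 4 and (3), and let $t\to0$. ∎

**Proposition 5.** *There is a constant $\varepsilon_0>0$ such that $\Delta(\mathbf f)\gtrsim\alpha^2d(\mathbf f)^2$ whenever $d(\mathbf f)\le\varepsilon_0$.*

*Proof of Theorem 4 from Proposition 5.* For $\sigma\in[0,1]$ let $f_i^\sigma(x)=P_{1-\sigma^2}f_i(\sigma x)$. This is the Ornstein–Uhlenbeck flow. It is an $L^1(\gamma)$-continuous path of triples from $(1,1,1)$ to $\mathbf f$. Since $H^2\le\|\cdot\|_1$, the function $\sigma\mapsto d(\mathbf f^\sigma)$ is continuous.

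For $\sigma>0$, take $t=1-\sigma^2$ in (7) and average over $z$ distributed as $\sigma G$. This gives $\Delta(\mathbf f^\sigma)\le\Delta(\mathbf f)$. If $d(\mathbf f)>\varepsilon_0$, choose $\sigma$ with $d(\mathbf f^\sigma)=\varepsilon_0$. Then $\Delta(\mathbf f)\gtrsim\alpha^2\varepsilon_0^2$, which suffices because $d(\mathbf f)^2\le6$. ∎

### 2.3. Normalizations

From here to the end of Section 5 we prove Proposition 5. Put $\varepsilon=d(\mathbf f)$, which we may assume positive and small.

The quantities $\Delta$ and $d$, the relations (2) and (7), and Lemma 3 are unaffected by permuting the indices. They are also unaffected by replacing $(u_i,s_i,f_i(x))$ with $(-u_i,-s_i,f_i(-x))$. So we may assume
$$|s_1|=\alpha,\qquad 1\lesssim|s_2|,|s_3|\le1,\qquad|\rho_{12}|,|\rho_{13}|\lesssim\alpha,\qquad\rho:=\rho_{23}=\sqrt{1-\alpha^2}.\tag{8}$$
Then $|\rho_{ij}|\le\rho$ for all $i\ne j$. Using $(s_2+s_3)u_2=-s_1u_1+s_3(u_2-u_3)$, we also have
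$$|u_2-u_3|\le\sqrt2\,\alpha,\qquad|s_2+s_3|\le3\alpha,\qquad 1-\rho\ge\frac{\alpha^2}2,\qquad\frac2{1+\rho}\ge1+\frac{\alpha^2}4.\tag{9}$$

The infimum defining $d(\mathbf f)$ is attained. Indeed, for each $i$, the Gaussians of a minimizing sequence are eventually within Hellinger distance $1$ of one another. The formula
$$\int\sqrt{\gamma\,\gamma_{a,\Sigma}}=(\det\Sigma)^{1/4}\det\big(\tfrac{I+\Sigma}2\big)^{-1/2}e^{-a\cdot(I+\Sigma)^{-1}a/4}$$
and affine invariance then confine their parameters to a compact set.

The constraint $\sum s_ia_i=0$ means that $a_i=u_i\cdot a$ for some $a\in(\mathbb R^n)^2$. Since $\sum c_i=2$, pushing each $f_i\gamma$ forward by $x\mapsto\Sigma^{-1/2}(x-a_i)$ preserves $J$ and $d$. We may therefore assume that the minimizer is $(\gamma,\gamma,\gamma)$.

Put $y_i=\sqrt{f_i}-1$, and let $y_{i,k}$ be its Hermite component of degree $k$. The first-order conditions in $\Sigma$ and in $(a_i)$ give
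$$\sum_i\|y_i\|_{L^2(\gamma)}^2=\varepsilon^2,\qquad\sum_iy_{i,2}=0,\qquad y_{i,1}=s_i\ell\ \text{ for one linear function }\ell.\tag{10}$$

## 3. Stopped martingales

Let $W$ be a standard Brownian motion in $(\mathbb R^n)^2$ on $[0,1]$. Each $B^i=u_i\cdot W$ is a standard Brownian motion in $\mathbb R^n$.

A *functional* is a square-integrable function, scalar or Hilbert-valued, on the Wiener space of $\mathbb R^n$-valued paths. We write $\phi_k$ for the component of $\phi$ in the $k$th Wiener chaos. The operator $T_\sigma\phi(\omega)=\mathbb E_{\omega'}\phi(\sigma\omega+\sqrt{1-\sigma^2}\,\omega')$ multiplies $\phi_k$ by $\sigma^k$. We use three standard facts [Nu, Chapter 1], in which $u,u'\in\mathbb R^2$ are unit vectors.

**(W1)** $\mathbb E\langle\phi(u\cdot W),\psi(u'\cdot W)\rangle=\sum_{k\ge0}(u\cdot u')^k\langle\phi_k,\psi_k\rangle_{L^2}$.

**(W2)** (Nelson's hypercontractivity.) For scalar functionals and $a,b\ge1$ with $(a-1)(b-1)\ge(u\cdot u')^2$,
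$$\mathbb E|\phi(u\cdot W)\psi(u'\cdot W)|\le\|\phi\|_a\|\psi\|_b.$$
In particular, $\|T_{1/\sqrt3}\,\phi\|_4\le\|\phi\|_2$ and $\|\phi_k\|_2\le3^{k/2}\|\phi\|_{4/3}$.

**(W3)** The chaos components of a square-integrable adapted process are adapted. The Itô integral is an isometry, and it sends the $k$th component of the process to the $(k+1)$st component of its integral.

Let $M^i_t=\mathbb E[f_i(B^i_1)\mid\mathcal F_t]=P_{1-t}f_i(B_t^i)$. This is a continuous martingale with $M_0^i=1$, and it is positive on $[0,1)$. By martingale representation there is a process $v_i$, adapted to $B^i$, such that for $t<1$
$$M^i_t=\exp\big(I^i_t-\tfrac12Q^i_t\big),\qquad I^i_t=\int_0^tv_i\cdot dB^i,\qquad Q^i_t=\int_0^t|v_i|^2\,ds.$$
Define
$$Z^i_t=\sqrt{Q^i_t}+\sup_{s\le t}|I^i_s|,\qquad\tau_i=1\wedge\inf\{t<1:Z^i_t\ge1\},\qquad\tau=\min_i\tau_i.$$
The process $Z^i$ is continuous and non-decreasing. Let $Z^i_1\in[0,\infty]$ be its limit. When this limit is finite, the formula for $M^i_t$ extends to $t=1$. Finally, put
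$$D=\sum_is_iv_i,\qquad\mathcal D=\mathbb E\int_0^\tau|D|^2\,dt.$$

Let $N=\prod_i(M^i)^{c_i}$. Itô's formula and the second identity in (2) give
$$dN=N\sum_ic_iv_i\cdot dB^i-\frac\nu2\,N|D|^2\,dt.\tag{11}$$
On $[0,\tau]$ we have $Q^i\le1$ and $|\log N|\le\sum|c_i|\lesssim1$. So the stopped stochastic integral has mean zero. The strong Markov property and (7) give $(\mathbb EN_\tau-J)/\nu\ge0$. Hence
$$\Delta(\mathbf f)\ge\frac{1-\mathbb EN_\tau}\nu=\frac12\,\mathbb E\int_0^\tau N|D|^2\,dt\gtrsim\mathcal D.\tag{12}$$
It remains to prove that $\mathcal D\gtrsim\alpha^2\varepsilon^2$.

Let $\|\cdot\|$, without a subscript, denote the norm of $L^2([0,1];\mathbb R^n)$. A *cutoff* is a Borel function $\chi$ with $1_{[0,1/4]}\le\chi\le1_{[0,1)}$. Given cutoffs $\chi_1,\chi_2,\chi_3$, put
$$\xi_i(t)=\chi_i(Z^i_t)\,v_i(t),\qquad S=\sum_is_i\xi_i.$$
Each $\xi_i$ is a functional of $B^i$ alone, and $\|\xi_i\|^2\le Q^i_{\tau_i}\le1$. Define scalar functionals $U_i,V_i$ by
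$$U_i(B^i)=\int_0^1\xi_i\cdot dB^i,\qquad V_i(B^i)=2y_i(B^i_1).$$
The chaos components of $V_i$ are $V_{i,k}(B^i)=2y_{i,k}(B^i_1)$.

**Lemma 6.** *Uniformly in the cutoffs:*

1. $\mathbb E\min\{Z_1^i,1\}^2\lesssim\varepsilon^2$. *In particular,* $\mathbb EQ^i_{\tau_i}\lesssim\varepsilon^2$ *and* $\mathbb P(Z^i_1>1/8)\lesssim\varepsilon^2$.
2. $\varepsilon^2\lesssim\sum_i\|U_i\|_2^2$.
3. $\|U_{i,k}-V_{i,k}\|_2\lesssim\varepsilon^{3/2}$ *for* $k=1,2$.

*Proof.* We drop the index $i$, except on $\tau_i$. Note that $\|y\|_2^2=2(1-\mathbb E\sqrt{M_1})$. By Doob's inequality, $\mathbb EZ_\sigma^2\le9\,\mathbb EQ_\sigma$ for every stopping time $\sigma\le\tau_i$.

(1) The process $\sqrt M$ is a supermartingale with drift $-\frac18\sqrt M|v|^2$, and it is bounded below on $[0,\tau_i]$. Hence
$$\tfrac12\|y\|_2^2\ge1-\mathbb E\sqrt{M_{\tau_i}}=\tfrac18\,\mathbb E\int_0^{\tau_i}\sqrt M|v|^2\,dt\gtrsim\mathbb EQ_{\tau_i}\gtrsim\mathbb EZ_{\tau_i}^2.$$
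Finally, $Z_{\tau_i}=\min\{Z_1,1\}$.

(2) Let $\sigma=1\wedge\inf\{t<1:Z_t\ge1/4\}$. Then
$$\sqrt{M_1}\ge1+\tfrac12I_\sigma-18Z_\sigma^2 .$$
If $\sigma=1$, this follows from $e^x\ge1+x$. If $\sigma<1$, then $Z_\sigma=1/4$ and the right side is at most $0$. Taking expectations gives
$$\|y\|_2^2\le36\,\mathbb EZ_\sigma^2\lesssim\mathbb EQ_\sigma\le\mathbb E\|\xi\|^2=\|U\|_2^2.$$

(3) By (1), $\|U-V\|_2\lesssim\varepsilon$. On $\{Z_1\le1/4\}$ we have $U=I_1$ and $V=2(e^{I_1/2-Q_1/4}-1)$, so $|U-V|\lesssim Z_1^2$ there. The complement has probability $\lesssim\varepsilon^2$. By (1) and Cauchy–Schwarz, $\|U-V\|_1\lesssim\varepsilon^2$. Interpolation gives $\|U-V\|_{4/3}\lesssim\varepsilon^{3/2}$, and (W2) finishes the proof. ∎

## 4. A lower bound for $S$

**Lemma 7.** *For small $\varepsilon$, uniformly in the cutoffs, $\mathbb E\|S\|^2\gtrsim\alpha^2\varepsilon^2$.*

*Proof.* By (W1) and (W3),
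$$\mathbb E\|S\|^2=\sum_{k\ge1}\Theta_k^2,\qquad\Theta_k=\Big\|\sum_is_i\,u_i^{\otimes(k-1)}\otimes U_{i,k}\Big\|_2.$$
Let $\{i,j,l\}=\{1,2,3\}$, and let $u_j^\perp$ be a unit vector orthogonal to $u_j$. By (2), $|u_i\cdot u_j^\perp|=|s_l|$.

For $k\ge3$, contract with the unit tensor $u_j^\perp\otimes u_l^\perp\otimes u_i^{\otimes(k-3)}$. Only the $i$th term survives, so
$$\Theta_k\ge|s_1s_2s_3|\,\|U_{i,k}\|_2\gtrsim\alpha\|U_{i,k}\|_2.$$

For $k=2$, contract with $u_l^\perp$. Since $s_iu_i\cdot u_l^\perp=-s_ju_j\cdot u_l^\perp$,
$$\Theta_2\ge|s_is_j|\,\|U_{i,2}-U_{j,2}\|_2\gtrsim\alpha\|U_{i,2}-U_{j,2}\|_2.$$
By (10) and Lemma 6(3), $\|\sum_iU_{i,2}\|_2\lesssim\varepsilon^{3/2}$. Hence $\|U_{i,2}\|_2\lesssim\Theta_2/\alpha+\varepsilon^{3/2}$.

For $k=1$, (10) and Lemma 6(3) give $(\sum s_i^2)\|\ell\|_2\lesssim\Theta_1+\varepsilon^{3/2}$. Hence $\|U_{i,1}\|_2\lesssim\Theta_1+\varepsilon^{3/2}$.

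Each $U_i$ has mean zero. Summing over $k$ and using Lemma 6(2), we obtain
$$\varepsilon^2\lesssim\alpha^{-2}\,\mathbb E\|S\|^2+\varepsilon^3.$$
The last term is absorbed when $\varepsilon$ is small. ∎

## 5. Upper bounds for $S$

We now compare $\mathbb E\|S\|^2$ with $\mathcal D$. The first bound suffices when $\alpha$ is bounded below. In particular, it already gives a dimension-free constant for fixed exponents.

**Lemma 8.** *With $\chi_1=\chi_2=\chi_3=1_{[0,1)}$, we have $\mathbb E\|S\|^2\lesssim\mathcal D+\varepsilon^{2+\alpha^2/2}$.*

*Proof.* On $[0,\tau)$ we have $S=D$. If $\tau\le t<1$ and $\xi_i(t)\ne0$, then $\tau_j<1$ for some $j\ne i$. Thus
$$\mathbb E\|S\|^2\le\mathcal D+3\sum_{i\ne j}\mathbb E\big[\|\xi_i\|^2\,1_{\{\tau_j<1\}}\big].$$
The two factors are $[0,1]$-valued functionals of $B^i$ and $B^j$, and each has mean $\lesssim\varepsilon^2$. By (W2) with $a=b=1+\rho$, each term is $\lesssim\varepsilon^{4/(1+\rho)}$. Now use (9). ∎

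When $\alpha$ is small, $B^2$ and $B^3$ are almost equal, and both are almost independent of $B^1$. Let $\mathcal B=\{\tau_1<1\}$. This event depends only on $B^1$, and $\mathbb P(\mathcal B)\lesssim\varepsilon^2$. The next lemma shows that a difference of functionals of $B^2$ and $B^3$ cannot concentrate on it.

**Lemma 9.** *Let $\alpha$ be small. Let $\phi,\psi$ be functionals with values in the unit ball of a Hilbert space, and put $R=\phi(B^2)-\psi(B^3)$. Then*
$$\mathbb E[1_{\mathcal B}|R|^2]\lesssim\sqrt\varepsilon\;\mathbb E|R|^2+\alpha^2\varepsilon^3.$$

*Proof.* Put $x=\mathbb E|R|^2\le4$. By (W1),
$$x=\sum_k\Big[\rho^k\|\phi_k-\psi_k\|_2^2+(1-\rho^k)\big(\|\phi_k\|_2^2+\|\psi_k\|_2^2\big)\Big].$$
In particular, $\|\phi-\psi\|_2^2\le2x$. By (9), $1-\rho^k\gtrsim\min\{1,k\alpha^2\}$. Therefore
$$\sum_k(1-t^k)\|\phi_k\|_2^2\lesssim x\qquad\text{whenever }0\le t\le1\text{ and }1-t\lesssim\alpha^2,\tag{13}$$
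and likewise for $\psi$.

Since $\alpha$ is small, (8) and (9) provide a unit vector $e\perp u_1$ with $e\cdot u_2>0$ and $e\cdot u_3>0$. The Brownian motion $B^\perp=e\cdot W$ is independent of $B^1$. Write
$$R=[\phi(B^2)-\phi(B^\perp)]+[\phi(B^\perp)-\psi(B^\perp)]+[\psi(B^\perp)-\psi(B^3)].$$
By independence, the square of the middle term has integral at most $2x\,\mathbb P(\mathcal B)$ over $\mathcal B$. We estimate the first term; the third is treated in the same way.

Write $u_2=au_1+\sqrt{1-a^2}\,e$ with $a=\rho_{12}$, and set
$$\sigma=(1+2a^2)^{-1/2},\qquad u'=\sigma\big(\sqrt3\,a\,u_1+\sqrt{1-a^2}\,e\big).$$
Then $|u'|=1$, $1-\sigma\lesssim\alpha^2$ and $1-u'\cdot e\lesssim\alpha^2$.

Let $\mathcal K$ be the operator $T_{1/\sqrt3}$ acting in the variable $B^1$, with $B^\perp$ fixed. It fixes $\phi(B^\perp)$. It sends $\phi(u'\cdot W)$ to $(T_\sigma\phi)(B^2)$, because $2a^2\sigma^2=1-\sigma^2$. Hence
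$$\phi(B^2)-\phi(B^\perp)=\mathcal K\big[\phi(u'\cdot W)-\phi(B^\perp)\big]+(\phi-T_\sigma\phi)(B^2).\tag{14}$$

By (W2) and Hölder's inequality, $1_{\mathcal B}T_{1/\sqrt3}$ has norm at most $\mathbb P(\mathcal B)^{1/4}$ on scalar $L^2$. Tensoring with the identity of a Hilbert space does not change this norm. So by (W1) and (13), the square of the first term of (14) has integral over $\mathcal B$ at most
$$2\,\mathbb P(\mathcal B)^{1/2}\sum_k\big(1-(u'\cdot e)^k\big)\|\phi_k\|_2^2\lesssim\varepsilon x.$$

For the second term, let $F=|\phi-T_\sigma\phi|^2$. Then $F\le4$, and $\mathbb EF\lesssim x$ by (13). Put $\zeta=\max\{\rho_{12}^2,\rho_{13}^2\}\lesssim\alpha^2$. By (W2) with exponents $2$ and $1+\zeta$,
$$\mathbb E[1_{\mathcal B}F(B^2)]\le\mathbb P(\mathcal B)^{1/2}\|F\|_{1+\zeta}\lesssim\varepsilon\,x^{1/(1+\zeta)}.$$

Altogether, $\mathbb E[1_{\mathcal B}|R|^2]\lesssim\varepsilon\,x^{1/(1+\zeta)}$. If $x\le\alpha^2\varepsilon^3$, the lemma is trivial. Otherwise
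$$x^{1/(1+\zeta)}\le x\,(\alpha^2\varepsilon^3)^{-\zeta}\lesssim x\,\varepsilon^{-1/2},$$
since $\alpha^{-2\zeta}\lesssim1$, and $3\zeta\le1/2$ for small $\alpha$. ∎

**Lemma 10.** *Let $\alpha$ and $\varepsilon$ be small, and suppose that $\mathcal D\le\alpha^2\varepsilon^2$. Take $\chi_1=1_{[0,1)}$. Take $\chi_2=\chi_3=\chi$, where $\chi$ equals $1$ on $[0,\frac14]$, equals $0$ on $[\frac12,\infty)$, and is affine in between. Then*
$$\mathbb E\|S\|^2\lesssim\mathcal D+\sqrt\beta\,\alpha^2\varepsilon^2,\qquad\text{where }\beta=\alpha^2+\frac1{\log(1/\varepsilon)}.$$

*Proof.* **Step 1: the processes $Z^2$ and $Z^3$ are close up to time $\tau$.** Put
$$\Lambda=\|(v_2-v_3)1_{[0,\tau)}\|+\sup_{t\le\tau}|I^2_t-I^3_t|.$$
Then $|Z^2_t-Z^3_t|\le\Lambda$ for $t\le\tau$. Since $D=s_2(v_2-v_3)+s_1v_1+(s_2+s_3)v_3$, (8) and (9) give
$$v_2-v_3=D/s_2+\alpha\eta,\qquad|\eta|\lesssim|v_1|+|v_3|.$$
Consequently
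$$I^2-I^3=\frac1{s_2}\int D\cdot dB^2+\alpha L,\qquad L=\int\eta\cdot dB^2+\frac1\alpha\int v_3\cdot d(B^2-B^3).$$
Thus $\Lambda\le\Lambda_0+\alpha\Lambda_1$, where $\Lambda_0$ collects the two terms involving $D$, and
$$\Lambda_1=\|\eta1_{[0,\tau)}\|+\sup_{t\le\tau}|L_t|.$$
By (9), both $\|\eta1_{[0,\tau)}\|^2$ and $\langle L\rangle_\tau$ are $\lesssim Q^1_\tau+Q^3_\tau$. This last quantity is at most $2$ and has mean $\lesssim\varepsilon^2$. The Burkholder–Davis–Gundy inequalities for scalar martingales give
$$\mathbb E\Lambda_0^2\lesssim\mathcal D,\qquad\mathbb E\Lambda_1^2+\mathbb E\Lambda_1^4\lesssim\varepsilon^2.\tag{15}$$
In particular, $\mathbb E\Lambda^2\lesssim\alpha^2\varepsilon^2$.

**Step 2: the cutoff $\chi$ is rarely active.** Let $\Omega=\{\max(Z^2_1,Z^3_1)>1/4\}$. We claim that
$$\mathbb P(\Omega)\lesssim\beta\varepsilon^2.\tag{16}$$
Let $\psi$ equal $0$ on $[0,\frac18]$, equal $1$ on $[\frac14,\infty]$, and be affine in between. Put $\Psi_j=\psi(Z^j_1)$ for $j=2,3$.

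Outside $\mathcal B$ we have $|\Psi_2-\Psi_3|\le8\Lambda$. This is clear if $\tau=1$. If $\tau<1$, then one of $Z^2_\tau,Z^3_\tau$ equals $1$, say the first. In that case $\Psi_2=1$ and $1\ge\Psi_3\ge\psi(Z^3_\tau)\ge1-8\Lambda$.

On $\mathcal B$ we use Lemma 9, and absorb the term with the factor $\sqrt\varepsilon$. This yields
$$\mathbb E(\Psi_2-\Psi_3)^2\lesssim\alpha^2\varepsilon^2.$$

By Lemma 6(1), for small $\varepsilon$ each $\Psi_j$ vanishes outside an event of probability at most $\varepsilon$. By (W2), Hölder's inequality and (9),
$$\mathbb E\Psi_2\Psi_3\le\|\Psi_2\|_{1+\rho}\|\Psi_3\|_{1+\rho}\le\varepsilon^{\alpha^2/4}\|\Psi_2\|_2\|\Psi_3\|_2.$$
Since $\Psi_2^2+\Psi_3^2\ge1_\Omega$, it follows that
$$(1-\varepsilon^{\alpha^2/4})\,\mathbb P(\Omega)\le\mathbb E(\Psi_2-\Psi_3)^2\lesssim\alpha^2\varepsilon^2.$$
The inequality $(1-e^{-x})^{-1}\le1+1/x$ now gives (16).

**Step 3: times before $\tau_1$.** On $[0,\tau)$,
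$$S=\chi(Z^2)D+s_1\big(1-\chi(Z^2)\big)v_1+s_3\big(\chi(Z^3)-\chi(Z^2)\big)v_3.$$
The last two terms vanish outside $\Omega$, and $\|v_i1_{[0,\tau)}\|\le1$. Hence
$$\|S1_{[0,\tau)}\|\le\|D1_{[0,\tau)}\|+1_\Omega(\alpha+4\Lambda).$$

If $[\tau,\tau_1)$ is non-empty, then $\max(Z^2_\tau,Z^3_\tau)=1$, so $\Omega$ occurs. If moreover $\Lambda\le1/2$, then $\xi_2=\xi_3=0$ after time $\tau$. If instead $\Lambda>1/2$, then $\|\xi_2\|+\|\xi_3\|\le2\le4\Lambda$. In all cases,
$$\|S1_{[\tau,\tau_1)}\|\le1_\Omega(\alpha+4\Lambda).$$

By Cauchy–Schwarz, (15) and (16),
$$\mathbb E\|S1_{[0,\tau_1)}\|^2\lesssim\mathcal D+\alpha^2\,\mathbb P(\Omega)+\alpha^2\big(\mathbb P(\Omega)\,\mathbb E\Lambda_1^4\big)^{1/2}\lesssim\mathcal D+\sqrt\beta\,\alpha^2\varepsilon^2.$$

**Step 4: times after $\tau_1$.** The interval $[\tau_1,1)$ is non-empty only on $\mathcal B$. On this interval $\xi_1=0$, so $S$ agrees with $R=s_2\xi_2+s_3\xi_3$. Since $R=S-s_1\xi_1$, we have $\mathbb E\|R\|^2\lesssim\mathbb E\|S\|^2+\alpha^2\varepsilon^2$. Lemma 9 gives
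$$\mathbb E\|S1_{[\tau_1,1)}\|^2\le\mathbb E[1_{\mathcal B}\|R\|^2]\lesssim\sqrt\varepsilon\,\big(\mathbb E\|S\|^2+\alpha^2\varepsilon^2\big).$$
Add this to Step 3, absorb $\sqrt\varepsilon\,\mathbb E\|S\|^2$, and use $\varepsilon\le\beta$. ∎

**Proof of Proposition 5.** By (12) it suffices to show $\mathcal D\gtrsim\alpha^2\varepsilon^2$. We may therefore assume $\mathcal D\le\alpha^2\varepsilon^2$.

For small $\alpha$ and $\varepsilon$, Lemmas 7 and 10 give
$$\alpha^2\varepsilon^2\lesssim\mathcal D+\sqrt\beta\,\alpha^2\varepsilon^2.$$
Fix constants $\alpha_0,\varepsilon_1>0$ such that this holds, and the last term can be absorbed, whenever $\alpha\le\alpha_0$ and $\varepsilon\le\varepsilon_1$.

For $\alpha>\alpha_0$, Lemmas 7 and 8 give
$$\alpha^2\varepsilon^2\lesssim\mathcal D+\alpha_0^{-2}\varepsilon^{\alpha_0^2/2}\,\alpha^2\varepsilon^2.$$
Choose $\varepsilon_0\le\varepsilon_1$ so that this last term can also be absorbed for $\varepsilon\le\varepsilon_0$. ∎

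This proves Theorem 4, and with it Theorem 1(a),(b).

## 6. Optimality: proof of Theorem 1(c)

We return to the labelling of Section 2.1. Let $\varphi$ be a bounded odd function of the first coordinate, with $\int\varphi^2\gamma=1$ and $\int x_1\varphi\,\gamma=0$. It is orthogonal in $L^2(\gamma)$ to all polynomials of degree at most $2$. For real $\ell_1,\ell_2$ and small $t$, take
$$f_1=1+t\ell_1\varphi,\qquad f_2=1+t\ell_2\varphi,\qquad f_3=1.$$

The functions $\sqrt{\gamma_{a,\Sigma}/\gamma}$ form a smooth embedded finite-dimensional submanifold of $L^2(\gamma)$. Its tangent space at $1$ consists of polynomials of degree at most $2$, so $\varphi$ is normal to it. Since $\sqrt{f_i}=1+t\ell_i\varphi/2+O(t^2)$, we get
$$d_{p,q}(\phi_1,\phi_2)^2=\tfrac14t^2(\ell_1^2+\ell_2^2)+o(t^2).$$

Put $b_i=c_i(1-c_i)$. By (6), $|1-\mathcal Y(\phi_1,\phi_2)|\le|1-J|$. Taylor's formula gives
$$1-J=\tfrac12t^2\Big[b_1\ell_1^2+b_2\ell_2^2-2c_1c_2\ell_1\ell_2\,\mathbb E\,\varphi(u_1\cdot G)\varphi(u_2\cdot G)\Big]+O(t^3).$$
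So the power $2$ cannot be lowered.

Suppose that $|1-\mathcal Y|\ge K d_{p,q}^2$ for all pairs of densities. Taking $(\ell_1,\ell_2)=(1,0)$ and $(0,1)$ gives
$$K\le\frac2{p|p'|},\qquad K\le\frac2{q|q'|}.$$
This settles the reverse case, where $p,q>r$ and $m(p,q)=\min\{1/|p'|,1/|q'|\}$.

In the forward case it remains to show $K\le2/r$. Take $(\ell_1,\ell_2)=(\sqrt{b_2},-\sqrt{b_1})$. After letting $t\to0$, let $\varphi$ tend in $L^2(\gamma)$ to the normalized third Hermite polynomial. The expectation above then tends to $\rho_{12}^3$. Since $\rho_{12}=-\sqrt{b_1b_2}/(c_1c_2)$ and $1-\rho_{12}^2=1/(rc_1c_2)$, we obtain
$$K\le\frac{4b_1b_2(1-\rho_{12}^2)}{b_1+b_2}=\frac{4(1-c_1)(1-c_2)}{r(b_1+b_2)}\le\frac2r.$$
The last step uses $c_1+c_2>1$, which gives $b_1,b_2\ge(1-c_1)(1-c_2)$. ∎

## 7. The entropy power inequality: proof of Theorem 2

We follow Lieb's derivation of the entropy power inequality from Young's inequality [Li], keeping the remainder. Let $\mu=1-\lambda$. Write $\delta(X,Y)$ for the left side in Theorem 2, and $d_0(X,Y)^2$ for the infimum on the right. The quantity $d_0$ is continuous under $L^1$ convergence of the densities.

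**Truncated densities.** Suppose first that $f,g$ vanish outside a bounded set, and that their non-zero values lie in a compact subset of $(0,\infty)$. Let $\tilde f,\tilde g$ be the densities of $\sqrt\lambda X$ and $\sqrt\mu\,Y$. For small $\theta>0$ take
$$1/p=1-\lambda\theta,\qquad1/q=1-\mu\theta,\qquad1/r=1-\theta.$$

The functions $k_\theta=\tilde f^{1/p}*\tilde g^{1/q}$ are uniformly bounded and vanish outside a fixed bounded set. They satisfy $|\partial_\theta k_\theta|\le Ck_\theta$, with $C$ depending on $\tilde f,\tilde g$. We may therefore differentiate under the integral:
$$\frac d{d\theta}\Big|_{\theta=0}\log\|k_\theta\|_r=-h(\sqrt\lambda X+\sqrt\mu\,Y)+\lambda h(\sqrt\lambda X)+\mu h(\sqrt\mu\,Y).$$
By (4), the derivative of $\log A^n$ at $\theta=0$ is $\frac n2(\lambda\log\lambda+\mu\log\mu)$. Hence
$$\mathcal Y(\tilde f,\tilde g)=1-\theta\,\delta(X,Y)+o(\theta).$$
For small $\theta$ we have $m(p,q)=\theta\min\{\lambda,\mu\}$. Also
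$$d_{p,q}(\tilde f,\tilde g)=d_0(\sqrt p\,X,\sqrt q\,Y)\longrightarrow d_0(X,Y).$$
Theorem 1(a) now gives the result.

**General densities.** The entropy of $\sqrt\lambda X+\sqrt\mu\,Y$ is well defined in $(-\infty,\infty]$. Indeed, by Jensen's inequality, convolution with a probability density does not increase $\int\phi\log_+\phi$.

Consider the events
$$E_k=\{|X|\le k,\ 1/k\le f(X)\le k\},\qquad E_k'=\{|Y|\le k,\ 1/k\le g(Y)\le k\}.$$
Let $X_k,Y_k$ be $X,Y$ conditioned on these events. Conditioning on the events or on their complements splits $(X,Y)$ into at most four pairs. Each pair consists of independent vectors with finite entropies.

The entropy of the sum is at least the average of its conditional entropies. The entropy $h(X)$ equals the average of its conditional entropies plus $h_2(\mathbb P(E_k))$, where $h_2$ is the binary entropy, and likewise for $Y$. The entropy power inequality $\delta\ge0$ holds for all densities of finite entropy (see [EGK, Theorem 1.3]). Applying it to the pairs other than $(X_k,Y_k)$ gives
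$$\delta(X,Y)\ge\mathbb P(E_k)\,\mathbb P(E_k')\,\delta(X_k,Y_k)-\lambda h_2(\mathbb P(E_k))-\mu h_2(\mathbb P(E_k')).$$
Apply the truncated case to $(X_k,Y_k)$ and let $k\to\infty$. Both probabilities tend to $1$, and $d_0(X_k,Y_k)\to d_0(X,Y)$. ∎
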